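\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\RC}{\mathrm{RC}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\qq}{(\mathbf{q})}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

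\begin{document}

\title[Level-restricted rigged configurations]{Level-restricted rigged
configurations and coset branching functions for all affine types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schilling and Shimozono expressed the level-restricted generalized Kostka
polynomials of type $A$ as generating functions of rigged configurations.
We prove such a formula for every affine type, level and weight. The rigged
configurations that occur are cut out by linear inequalities attached to
positive roots. At weight zero this settles the level-restricted $X=M$
conjecture for all nonexceptional types. In the exceptional types it
settles the form in which the path sum is replaced by the affine Weyl group
sum. We also obtain positive fermionic formulas for the coset branching
functions of arbitrary triples of dominant weights, and we prove the
conjecture of Schilling and Shimozono on skew shapes.
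\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a tensor product of Kirillov--Reshetikhin crystals of an affine
Kac--Moody algebra. The level-restricted generalized Kostka polynomial
counts the highest weight vectors of a given weight in
$B\otimes B(\ell\La_0)$, graded by energy. It is a $q$-analogue of a fusion
multiplicity. The Weyl--Kac formula writes it as an alternating sum of
classically restricted polynomials. A fermionic formula removes the
cancellation from this sum.

For the classically restricted polynomials, fermionic formulas were
conjectured by Hatayama et al.~\cite{HKOTT,HKOTY}. They were proved in type
$A$ in \cite{KSS} and in all nonexceptional types in \cite{OSSc}. Less is
known under level-restriction. The conjecture of \cite{HKOTT,HKOTY}
concerns only the weight zero. Schilling and Shimozono
\cite[Theorem 5.7]{SS} treated all weights in type $A$, using bounds on the
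riggings that are indexed by tableaux. They deduced formulas for the coset
branching functions $b^\La_{\La'\La''}$ with $\La'$ rectangular and $\La''$
a multiple of $\La_0$, and conjectured an extension to skew shapes. Certain
tensor products of type $C_n^{(1)}$ were treated in \cite{OSSh}.

In this paper we define level-restricted rigged configurations for every
affine type and every weight (Definition~\ref{def lev}), and show that
their generating function is the level-restricted polynomial
(Theorem~\ref{main}). The result persists when further boundary weights are
inserted (Theorem~\ref{marked}). It implies the formula conjectured in
\cite{HKOTT,HKOTY} (Corollary~\ref{vacuum}). We also obtain positive
formulas for the characters of all integrable highest weight modules
(Theorem~\ref{char}) and for all their coset branching functions
(Theorem~\ref{branch}), and we prove the skew conjecture
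\cite[Conjecture 8.3]{SS} (Theorem~\ref{skew}).

The results have two limitations. In the exceptional types,
Kirillov--Reshetikhin crystals are not known to exist in general, and there
our theorem is about the alternating sum only. Outside type $A$ we prove
identities of generating functions, and do not claim that the bijection of
\cite{OSSc} matches the restricted sets.

The proof does not follow a bijection with paths. Its main input is the
classical crystal structure on rigged configurations, due to Schilling
\cite{Sch} and to Schilling and Scrimshaw \cite{SScr}. We show that these
crystals are described by one condition: every subconfiguration has
nonnegative cocharge. Level-restriction is the same condition after the
lengths are reflected by $u\mapsto\ell-u$. This explains a resemblance
noticed in type $A$ in \cite{Sch}. Minima of the cocharge over
subconfigurations appeared earlier as the type $A$ tau functions of Kuniba,
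Sakamoto and Yamada \cite{KSY}. The limit that we use to pass to affine
characters is a variant of the spinon limit of \cite[Section 5]{HKOTY}.

After fixing notation in Section~\ref{sec note}, we state the main theorem
in Section~\ref{sec rc}. Section~\ref{sec crystal} relates its inequalities
to the crystal operators. Section~\ref{sec ferm} contains the fermionic
expressions for Kostka polynomials, characters and branching functions. The
main proofs are in Section~\ref{sec proof}, and Section~\ref{sec skew}
treats skew shapes in type $A$.

\section{Notation}\label{sec note}

Let $\gh$ be an affine Kac--Moody algebra with nodes $0,\dots,n$, numbered
as in \cite{Kac}, and dual Coxeter number $h^\vee$. Let $\g$ be the simple
Lie algebra on the nodes $1,\dots,n$. We write $\alpha_a$, $h_a$,
$\omega_a$ for its simple roots, simple coroots and fundamental weights,
$P\supset P^+$ for its weights and dominant weights, and $\Wb$ for its Weyl
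group. Put $\varrho=\sum_a\omega_a$ and $\la^*=-w_0\la$. Let $-\theta$ be
the classical part of $\alpha_0$, and normalize the invariant form by
$|\theta|^2=2$. Set
\[
(t_a,d_a)=\begin{cases}
(2/|\alpha_a|^2,\,1)&\text{in untwisted types,}\\
(1,\,2)&\text{in type $A_{2n}^{(2)}$,}\\
(1,\,|\alpha_a|^2/2)&\text{in the other twisted types,}
\end{cases}
\qquad \ga_a=\frac{2d_a\alpha_a}{|\alpha_a|^2}.
\]
The number $d_a$ is called $t_a^\vee$ in \cite{HKOTT}. We have
$(\ga_a|\mu)=d_a\langle h_a,\mu\rangle$. Moreover $\ga_a=t_a\alpha_a$ and
$|\ga_a|^2=2t_ad_a$, except that $\ga_n=\alpha_n/2$ and $|\ga_n|^2=2$ in
type $A_{2n}^{(2)}$. The $\ga_a$ form a base of a finite root system
$\Delta$ with Weyl group $\Wb$ and dominant short root $\theta$. Its root
lattice $M$ is the translation lattice of the affine Weyl group. For an
integer $\ell\ge1$ let $P_\ell^+=\{\la\in P^+\mid(\la|\theta)\le\ell\}$.

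We work in $\Fc=\Q[P]((q))$ with the $q$-adic topology. Let $\chi_\la$ be
the irreducible character of $\g$, and let $[f:\la]$ be its coefficient in
$f\in\Fc^{\Wb}$. Both are extended to all $\la\in P$ so as to be
alternating under $\la\mapsto w(\la+\varrho)-\varrho$. Put $q_a=q^{d_a}$,
\[
\qq_\zeta=\prod_{a=1}^n(q_a;q_a)_{\langle h_a,\zeta\rangle},\qquad
\qq_\infty=\prod_{a=1}^n(q_a;q_a)_\infty .
\]

For $\la\in P_\ell^+$ let $\chi^\ell_\la=\chi_\la+O(q)$ be the character of
the irreducible $\gh$-module of highest weight $\ell\La_0+\la$, where
$e^{-\alpha_0}=qe^\theta$. It is invariant under $\Wb$ and under the
translations
\[
T_\beta(q^ke^\mu)=q^{k+(\mu|\beta)+\ell|\beta|^2/2}e^{\mu+\ell\beta}
\qquad(\beta\in M).
\]
The Weyl--Kac formula reads
\begin{equation}\label{WK}
\chi_\la^\ell=\Pi\sum_{\beta\in M}q^{\delta_\la(\beta)}
\chi_{\la+(\ell+h^\vee)\beta},\qquad
\delta_\la(\beta)=(\la+\varrho|\beta)+\tfrac12(\ell+h^\vee)|\beta|^2 .
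\end{equation}
Here $\Pi=\prod(1-e^{-\alpha})^{-\operatorname{mult}\alpha}$, taken over
the positive roots of $\gh$ that are not roots of $\g$. By
\cite[Proposition 6.3, Corollary 8.3]{Kac}, the imaginary roots contribute
$1/\qq_\infty$. The roots whose classical part is a positive multiple of
$\alpha_a$ contribute
\begin{equation}\label{Pia}
\frac1{(q_ae^{-\alpha_a};q_a)_\infty}\qquad\text{or}\qquad
\frac1{(qe^{-\ga_n};q^2)_\infty(q^4e^{-2\ga_n};q^4)_\infty},
\end{equation}
where the second expression applies only to $a=n$ in type $A_{2n}^{(2)}$.

\section{Rigged configurations}\label{sec rc}

\subsection{Review of definitions}

A \emph{string} is a triple $s=(a_s,u_s,x_s)$, consisting of a color
$a=a_s\in\{1,\dots,n\}$, a length $u_s\in t_a^{-1}\Z_{\ge0}$ and a rigging
$x_s\in d_a\Z$. In the usual language it is a row of $\nu^{(a)}$ with
$t_au_s$ boxes and label $x_s/d_a$. The strings $(a,0,0)$ are called
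trivial. A \emph{configuration} is a finite multiset of strings of positive
length. Write $\ga_s=\ga_{a_s}$. For a finite multiset $S$ of strings put
$\ga_S=\sum_{s\in S}\ga_s$, and let $\ga_S(v)$ be the same sum over the
strings longer than $v$. The cocharge of $S$ is
\begin{equation}\label{cc}
\begin{split}
\cc(S)&=\frac12\sum_{r,s\in S}(\ga_r|\ga_s)\min(u_r,u_s)+\sum_{s\in S}x_s\\
&=\frac12\int_0^\infty|\ga_S(v)|^2dv+\sum_{s\in S}x_s .
\end{split}
\end{equation}

Let $R$ be a finite multiset of pairs $(a,j)$ with $j\ge1$. In type $A$
these are the rectangles with $a$ rows and $j$ columns. For $\mu\in P^+$
let $R_\mu$ consist of $\langle h_a,\mu\rangle$ copies of $(a,1)$ for each
$a$. Given $R$, a multiset $b$ of strings determines the path
\[
p(u)=\La_R(u)-\sum_{s\in b}\min(u,u_s)\ga_s,\qquad
\La_R(u)=\sum_{(a,j)\in R}\min(t_au,j)\,\omega_a .
\]
Its weight is $\wt b=p(\infty)$. The vacancy numbers $p_a(u)=(\ga_a|p(u))$
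lie in $d_a\Z$ for $u\in t_a^{-1}\Z$. The \emph{corigging} of $s$ is
$y_s=p_{a_s}(u_s)-x_s$. Expanding the square gives
\begin{equation}\label{energy}
-\cc(b)=\frac12\int_0^\infty\bigl(|\dot p|^2-|\dot\La_R|^2\bigr)du
+\sum_{s\in b}y_s .
\end{equation}

The function $p_a$ vanishes at $0$, is concave on each interval that has no
length of color $a$ in its interior, and is nondecreasing after the last
such length. We refer to these properties as \emph{concavity}.

Let $\RC(\la;R)$ be the set of configurations of weight $\la$ whose
riggings and coriggings are nonnegative. By concavity all their vacancy
numbers are nonnegative, so these are the usual rigged configurations. Put
\begin{equation}\label{K}
\chi_R=\sum_{\la\in P^+}\ \sum_{b\in\RC(\la;R)}q^{-\cc(b)}\chi_\la,\qquad
K_{\la R}(q)=[\chi_R:\la].
\end{equation}
Thus $K_{\la R}$ is the fermionic form $M$ of \cite{HKOTT,HKOTY}. In type
$A$ it is the generalized Kostka polynomial of \cite{SS} divided by
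$q^{\|R\|}$. In every untwisted type, $K_{\la R}(q^{-1})$ is a graded
multiplicity in a fusion product of Kirillov--Reshetikhin modules
\cite{AK,DK}.

\subsection{Level-restricted polynomials and paths}

Say that $R$ has level at most $\ell$ if $j\le t_a\ell$ for all
$(a,j)\in R$. For such $R$ and $\la\in P_\ell^+$ define
\begin{equation}\label{Kl}
K^\ell_{\la R}(q)=\sum_{\beta\in M}q^{-\delta_\la(\beta)}
K_{\la+(\ell+h^\vee)\beta,\,R}(q).
\end{equation}
At $q=1$ this is the Kac--Walton formula. The next statement combines known
results. It is needed only to interpret our theorems in terms of paths.

\begin{prop}\label{paths}
Let $\gh$ be nonexceptional and $B=\bigotimes_{(a,j)\in R}B^{a,j}$. Let $D$
be the intrinsic energy on $B$, normalized as in \cite{OSSc}. Then
$K^\ell_{\la R}(q)=\sum q^{-D(b)}$, summed over the $b\in B$ of classical
weight $\la$ for which $b\otimes u_{\ell\La_0}$ is a highest weight vector.
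\end{prop}

\begin{proof}
The $X=M$ theorem \cite{OSSc} states that
$\sum_{b\in B}q^{-D(b)}e^{\wt b}=\chi_R$. By \cite[Theorem 3.2]{LS},
$B\otimes u_{\ell\La_0}$ is a disjoint union of Demazure crystals. On each
of them $-D$ is the affine degree up to a constant \cite[Lemma 7.3]{ST}.
The Weyl--Kac symmetrizer sends a Demazure character to the character of
the whole module. By \eqref{Kl} it sends $e^{\ell\La_0}\chi_R$ to
$\sum_\la K^\ell_{\la R}\chi_\la^\ell$. Now compare coefficients.
\end{proof}

\subsection{Level-restricted rigged configurations}

\begin{definition}\label{def lev}
Let $\la\in P_\ell^+$. An element $b\in\RC(\la;R)$ is \emph{restricted of
level $\ell$} if all its lengths are at most $\ell$ and every submultiset
$S\subset b$ satisfies
\begin{equation}\label{ineq}
\sum_{s\in S}x_s+\frac12\sum_{r,s\in S}(\ga_r|\ga_s)
\bigl(\ell-\max(u_r,u_s)\bigr)\ \ge\ (\la|\ga_S).
\end{equation}
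The set of these elements is denoted $\RC^\ell(\la;R)$.
\end{definition}

By Lemma~\ref{roots} below, it suffices to impose \eqref{ineq} when $\ga_S$
is a positive root of $\Delta$. In type $A$ the definition is equivalent to
that of \cite{SS}; see Remark~\ref{compare}. The following is our main
result.

\begin{theorem}\label{main}
Let $\gh$ be of any affine type, let $R$ have level at most $\ell$, and let
$\la\in P_\ell^+$. Then
\[
K^\ell_{\la R}(q)=\sum_{b\in\RC^\ell(\la;R)}q^{-\cc(b)} .
\]
\end{theorem}

\begin{ex}
In type $C_2^{(1)}$ we have $t_1=2$, $|\ga_1|^2=4$, $|\ga_2|^2=2$ and
$(\ga_1|\ga_2)=-2$. Take $R=R_{3\omega_1}$, $\la=\omega_1$ and $\ell=1$.
Each element of $\RC(\la;R)$ consists of $(2,1,0)$ together with $(1,1,0)$,
or $(1,1,1)$, or two copies of $(1,\frac12,0)$. The cocharges are $1,2,3$.
Only the first element violates \eqref{ineq}. Hence
$K^1_{\la R}=q^{-2}+q^{-3}$. This agrees with \eqref{Kl}, which gives
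$K_{\omega_1,R}-q^{-1}K_{3\omega_1,R}$.
\end{ex}

\subsection{Boundary weights}

Call a multiset $b$ of strings \emph{semistable} if $\cc(S)\ge0$ for all
finite $S\subset b$. For $\zeta\in P^+$, call it \emph{$\zeta$-bounded} if
$x_s\ge-(\ga_s|\zeta)$ for all $s\in b$. By \eqref{cc}, a $0$-bounded
multiset is semistable.

A \emph{marking} of $R$ is a sequence $\rho_0,\rho_1,\dots$ of dominant
weights such that $R$ contains $(a,t_ak+1)$ at least
$\langle h_a,\rho_k\rangle$ times, for all $a$ and $k$. It imposes on a
configuration $b$ the conditions
\begin{equation}\tag{$C_k$}
\bigl\{\bigl(a_s,\ u_s-k,\ y_s-(\ga_s|\rho_k)\bigr)\bigm| s\in b,\ u_s>k\bigr\}
\quad\text{is semistable.}
\end{equation}
These involve only colors, lengths and coriggings. Let $\Yc(R)$ be the set
of configurations that have nonnegative coriggings and satisfy all $(C_k)$.
The zero marking imposes no condition.

For marked $R$, let $\RC(\la;R)$ and $\RC^\ell(\la;R)$ be the intersections
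of the previous sets with $\Yc(R)$. Define $\chi_R$, $K_{\la R}$ and
$K^\ell_{\la R}$ by \eqref{K} and \eqref{Kl}. For level at most $\ell$ we
require in addition that $k+(\rho_k|\theta)\le\ell$ whenever $\rho_k\ne0$.

\begin{theorem}\label{marked}
Theorem~\ref{main} holds for every marked $R$ of level at most $\ell$.
\end{theorem}

The proof is given in Section~\ref{sec proof}. We write $[\rho]$ for
$R_\rho$ with the single mark $\rho_0=\rho$. In type $A$, the marked
multiset $[\rho]\cup R$ corresponds to the skew shape $\la/\rho$
(Theorem~\ref{skew}).

\section{Semistability and crystal operators}\label{sec crystal}

\subsection{Reduction to roots}

\begin{lemma}\label{roots}
Let $b$ be a multiset of strings.
\begin{enumerate}
\item If $\cc(S)\ge0$ for all $S\subset b$ with $\ga_S\in\Delta$, then $b$
is semistable.
\item If $b$ is $\la$-bounded, then $b$ is semistable if and only if its
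strings of length less than $(\la|\theta)$ form a semistable multiset.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $S$ a cluster if $\ga_S\in\Delta$ and $|\ga_S|\le|\ga_s|$ for all
$s\in S$. If two positive roots have negative inner product, their sum is a
root of the smaller of the two lengths. So the union of disjoint clusters
$S,S'$ with $(\ga_S|\ga_{S'})<0$ is a cluster.

Given any finite $S\subset b$, insert its strings in order of decreasing
length, each as a new cluster. After each insertion, merge clusters with
negative inner product for as long as possible. Let $S_1,\dots,S_m$ be the
final clusters. For every $v$, the strings longer than $v$ are those
inserted up to some stage. The clusters at that stage have pairwise
nonnegative inner products, and each lies in one $S_i$. Hence
$(\ga_{S_i}(v)|\ga_{S_j}(v))\ge0$ for $i\ne j$, and
$\cc(S)\ge\sum_i\cc(S_i)$ by \eqref{cc}. Thus it suffices to test clusters,
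which proves (1).

For a cluster $S$, all the numbers $|\ga_s|^2$ and $2(\ga_r|\ga_s)$ with
$r,s\in S$ are integer multiples of $|\ga_S|^2$. So $|\ga_S(v)|\ge|\ga_S|$
whenever $\ga_S(v)\neq0$. If $S$ is $\la$-bounded and has a string of
length at least $(\la|\theta)$, then
\[
\cc(S)\ge\tfrac12|\ga_S|^2(\la|\theta)-(\la|\ga_S)\ge0,
\]
because $\theta$ is the highest coroot of $\Delta$. This proves (2).
\end{proof}

\subsection{Crystal operators}

In type $A_{2n}^{(2)}$, the $\ga_a$ and $t_a$ are those of $D_{n+1}^{(2)}$
(of $A_1^{(1)}$ if $n=1$). After each $(n,j)\in R$ is listed twice, our
configurations become the configurations of the latter type whose riggings
of color $n$ are even. The operators $e_n,f_n$ are by definition the
squares of the operators of that type. The statements proved below for the
other types therefore carry over, and in their proofs we assume
$|\ga_a|^2=2t_ad_a$.

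Let $s\in b$ have color $a$. An upward (respectively downward) \emph{move}
of $s$ replaces $u_s$ by $u'=u_s\pm1/t_a$ and $x_s$ by $x_s\mp d_a$. All
other strings keep their coriggings. In other words, for $r\ne s$ the
rigging $x_r$ decreases by
\[
(\ga_r|\ga_a)\bigl(\min(u_r,u')-\min(u_r,u_s)\bigr).
\]
An upward move is \emph{admissible} if all longer strings of color $a$ have
larger rigging than $s$. A downward move is admissible if $u_s>0$, $x_s<0$,
and all shorter strings of color $a$ have larger rigging than $s$.

To apply $e_a$ or $f_a$ to a configuration $b$, adjoin a trivial string of
color $a$, and let $m_a\le0$ be the least rigging of color $a$. If $m_a<0$,
then $e_a$ moves down a shortest string of color $a$ with this rigging. If
$m_a<(\ga_a|\wt b)$, then $f_a$ moves up a longest one. Otherwise the
respective operator is undefined. Strings of length zero are then
discarded.

\begin{theorem}[\cite{Sch,SScr}]\label{crystal}
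An element of $\RC(\la;R)$ generates under the $e_a,f_a$ a crystal
isomorphic to the highest weight $\g$-crystal $B(\la)$. Its elements have
nonnegative coriggings and satisfy $d_a\varepsilon_a=-m_a$.
\end{theorem}

For simply-laced types this is \cite[Lemma 3.6, Theorem 3.7]{Sch}. We
recall the folding argument of \cite{SScr} in a form that includes the
exceptional types. Write each $\ga_a$ as the sum of an orbit of orthogonal
simple roots $\tilde\alpha_i$ of a simply-laced system, and define $k_a$ by
$6\alpha_a=k_a\ga_a$. Replace $\La_R(u)$ by $6\La_R(u/6)$. Replace each
string $(a,u,x)$ by the strings $(i,6u,k_ax/d_a)$, with $i$ in the orbit.
The new riggings of color $i$ are multiples of $k_a$, so $\tilde e_i^{k_a}$
and $\tilde f_i^{k_a}$ move a single string $k_a$ times. Hence $e_a$ and
$f_a$ become $\prod_i\tilde e_i^{k_a}$ and $\prod_i\tilde f_i^{k_a}$. These
operators generate $B(\la)$ by \cite[Theorem 5.1]{Kas}.

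For $T\subset b$ define
\[
F(T)=\cc(T)+\sum_{r\in b\setminus T}\bigl(\ga_r\big|\La_R(u_r)\bigr),
\qquad \tau_R(b)=\min_{T\subset b}F(T).
\]
Semistability is the condition $\tau_\emptyset(b)\ge0$.

\begin{lemma}\label{move}
A move preserves $\cc(b)$. An admissible move does not decrease
$\tau_R(b)$, for any $R$.
\end{lemma}

\begin{proof}
Let $s$, of color $a$, move from $u$ to $u'$, and let $F'$ be the new
function. If $s\in T$, then $F'(T)=F(T)$ by \eqref{cc}. The case $T=b$ is
the first claim. If $s\notin T$, put
\[
g(v)=\Bigl(\ga_a\Big|\sum_{r\in T}\min(v,u_r)\ga_r-\La_R(v)\Bigr).
\]
Then $F'(T)=F(T)-\sigma$, where $\sigma=g(u')-g(u)\in d_a\Z$. We may assume
$\sigma\ge d_a$.

We claim that $T$ has a string of color $a$ strictly beyond $u$ in the
direction of the move. For an upward move this holds because $g$ would
otherwise be nonincreasing on $[u,\infty)$. For a downward move we may
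adjoin a trivial string to $T$ and $b$, which affects neither the values of
$F$ nor admissibility. Let $r$ be a nearest such string, with
$|u_r-u|=m/t_a$. The function $g$ is convex between $u$ and $u_r$, so
$g(u_r)-g(u)\ge m\sigma$. Let $T^*$ be $T$ with $r$ replaced by $s$. By
\eqref{cc} and admissibility,
\[
F(T)-F(T^*)=x_r-x_s+g(u_r)-g(u)-md_a\ge d_a+m(\sigma-d_a)\ge\sigma .
\]
Hence $F'(T)\ge F(T^*)\ge\tau_R(b)$.
\end{proof}

Let $\Bc(R)$ be the set of semistable elements of $\Yc(R)$.

\begin{prop}\label{B}
For every marked $R$, the set $\Bc(R)$ is the disjoint union of the
crystals generated by the elements of the sets $\RC(\la;R)$. The cocharge
is constant on each of them.
\end{prop}

\begin{proof}
First let the marking be zero. By Lemma~\ref{move} and
Theorem~\ref{crystal}, the crystals lie in $\Bc(R)$ and have constant
cocharge. Conversely, let $b\in\Bc(R)$ have $m_a<0$, and let $s$ be the
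string selected by $e_a$. Concavity gives $p_a\ge x_s$ everywhere, and
\begin{equation}\label{strict}
p_a(v)>x_s\qquad(0\le v<u_s).
\end{equation}
So $s$ has nonnegative corigging after the move, and $e_ab\in\Bc(R)$ by
Lemma~\ref{move}. If $s$ reaches length zero, semistability makes it
trivial. After the move, $s$ is a longest string of color $a$ with least
rigging, and $f_ae_ab=b$. Each $e_a$ decreases the total length, so
iteration ends in some $\RC(\la;R)$.

It remains to show that $e_a$ and $f_a$ preserve $(C_k)$ on these crystals.
This is clear if the old and new lengths of the moved string $s$ are both
at most $k$. Otherwise both are at least $k$. Let $b^k$ consist of the
strings
\[
\bigl(a_r,\ u_r-k,\ x_r-(\ga_r|p(k))\bigr)\qquad(u_r\ge k),
\]
including $s$ if it is trivial. Let $R^k$ be obtained from
$\{(a,j-t_ak)\mid(a,j)\in R,\ j>t_ak\}$ by deleting $R_{\rho_k}$. With
respect to $R^k$, the coriggings of $b^k$ are $y_r-(\ga_r|\rho_k)$ for
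$u_r>k$, and $y_r\ge0$ for $u_r=k$.

If the riggings of $S\subset b^k$ are replaced by these coriggings, its
cocharge becomes $F(b^k\setminus S)-\cc(b^k)$, where $F$ is formed with
$R^k$. Thus $(C_k)$ is equivalent to $\tau_{R^k}(b^k)\ge\cc(b^k)$. The move
of $s$ fixes $p(k)$, so it induces a move of $b^k$. This move is
admissible, by \eqref{strict} in the downward case. Now apply
Lemma~\ref{move}.
\end{proof}

The tensor product rule for crystals now gives, for $\la\in P^+$,
\begin{equation}\label{LR}
\chi_\la\chi_R=\sum_{\substack{b\in\Bc(R)\\ b\ \la\text{-bounded}}}
q^{-\cc(b)}\chi_{\la+\wt b}.
\end{equation}

\begin{rem}\label{swap}
By \eqref{energy}, $\Bc(\emptyset)$ contains only the empty configuration.
Let $R$ be unmarked. For $b\in\RC(\la;R_\rho\cup R)$, let $\tilde b$ have
the same colors and lengths, and riggings $y_s-(\ga_s|\rho)$. Its
coriggings with respect to $R$ are the $x_s$. So
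$b\in\RC(\la;[\rho]\cup R)$ if and only if $\tilde b\in\Bc(R)$. In
particular $\chi_{[\rho]}=\chi_\rho$. By \eqref{LR},
$\chi_{[\rho]\cup R}$ is a $q$-analogue of $\chi_\rho\,\chi_R|_{q=1}$.
\end{rem}

\subsection{Lowest weight vectors}

\begin{prop}\label{lowest}
Let $\la\in P_\ell^+$. An element of $\RC(\la;R)$ is restricted of level
$\ell$ if and only if the lowest weight vector of its crystal has no string
longer than $\ell$.
\end{prop}

\begin{proof}
Let $b\in\Bc(R)$ have weight $\mu$ and lengths at most $\ell$. Adjoin
infinitely many trivial strings of each color, and reflect:
\[
b^\dagger=\bigl\{\bigl(a_s,\ \ell-u_s,\ x_s-(\ga_s|\mu)\bigr)\bigr\}.
\]
Call an element of $\Bc(R)$ good if its lengths are at most $\ell$ and its
reflection is semistable. Since
$\min(\ell-u,\ell-v)=\ell-u-v+\min(u,v)$, reflection turns a move into a
move in the opposite direction.

The move made by $e_a$ becomes an admissible upward move. If $b$ is good
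and $f_ab$ is defined, the selected string has negative rigging in
$b^\dagger$. By semistability it has positive length there, and $f_a$
becomes an admissible downward move. By Lemma~\ref{move}, goodness is
therefore constant on each crystal.

For a lowest weight vector, $b^\dagger$ has nonnegative riggings. So
goodness means just that the lengths are at most $\ell$. For a highest
weight vector, $b^\dagger$ is $\la$-bounded. By Lemma~\ref{roots}(2) we may
omit the reflected trivial strings, and semistability becomes \eqref{ineq}.
\end{proof}

\section{Fermionic expressions}\label{sec ferm}

\subsection{Level-restricted Kostka polynomials}

Here $R$ is unmarked and of level at most $\ell$. For $\la=0$ the
inequalities \eqref{ineq} hold automatically. Summing over the coriggings
in Theorem~\ref{main} gives the following.

\begin{cor}\label{vacuum}
In every affine type,
\[
K^\ell_{0R}(q)=\sum_\nu q^{c(\nu)}\prod_{a=1}^n\prod_{i=1}^{t_a\ell-1}
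\qbin{m_i^{(a)}+p_a(i/t_a)/d_a}{m_i^{(a)}}_{q_a}.
\]
The sum is over unrigged configurations $\nu$ of weight zero, with lengths
at most $\ell$ and nonnegative vacancy numbers. Here $m_i^{(a)}$ counts the
strings of color $a$ and length $i/t_a$, and $c(\nu)$ is the integral term
of \eqref{energy}.
\end{cor}

The right side is the form $M_\ell$ of \cite{HKOTT,HKOTY}. By
Proposition~\ref{paths}, this proves their level-restricted conjecture in
all nonexceptional types.

For general $\la$ there is also a $q$-binomial sum without signs, in
contrast to \cite[Theorem 6.2]{SS}. Let $n_a$ be the coefficient of $\ga_a$
in the highest root of $\Delta$. A block of $b$ consists of all its strings
of one color $a$ and one length. If there are $m\ge1$ of them, put
$m'=\max(m-n_a,0)$, and let $y$ be their least corigging. By
Lemma~\ref{roots}(1), only the $n_a$ smallest riggings of a block matter in
\eqref{ineq}. Call $b$ reduced if the $m'+1$ largest riggings of each block
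are equal. Then
\[
K^\ell_{\la R}(q)=\sum_{\substack{b\in\RC^\ell(\la;R)\\ b\text{ reduced}}}
q^{-\cc(b)}\prod_{\text{blocks}}\qbin{m'+y/d_a}{m'}_{q_a^{-1}} .
\]

\subsection{Characters}

Let $R$ be marked and of level at most $\ell$. Consider pairs $(c,\beta)$,
where $\beta\in M$ and $c$ is a configuration with all lengths less than
$\ell$. The path of the pair is
\[
p(u)=\La_R(u)-\sum_{s\in c}\min(u,u_s)\ga_s-u\beta\qquad(0\le u\le\ell),
\]
and coriggings are computed from this path. Let $\Tc^\ell(R)$ be the set of
pairs whose coriggings are nonnegative and satisfy all $(C_k)$. Put
\begin{gather*}
E(c,\beta)=\frac12\int_0^\ell\bigl(|\dot p|^2-|\dot\La_R|^2\bigr)du
+\sum_{s\in c}y_s,\\
\Theta_R^\ell=\frac1{\qq_\infty}\sum_{(c,\beta)\in\Tc^\ell(R)}
q^{E(c,\beta)}e^{p(\ell)} .
\end{gather*}
By positive definiteness, only finitely many pairs have $E$ below a given
bound. The same holds for $-\cc$ on $\Yc(R)$, by \eqref{energy}.

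\begin{theorem}\label{char}
We have $\Theta^\ell_R=\sum_{\la\in P_\ell^+}K^\ell_{\la R}(q)\chi^\ell_\la$.
In particular $\chi^\ell_\rho=\Theta^\ell_{[\rho]}$ for every
$\rho\in P_\ell^+$.
\end{theorem}

For $\rho=0$ the last identity is the string function formula conjectured
in \cite{KNS,HKOTT}. See \cite{BKP,Ge,OT} for earlier proofs for vacuum and
certain rectangular weights.

\subsection{Branching functions}

Let $\ell=\ell'+\ell''$, $\la'\in P^+_{\ell'}$ and $\la''\in P^+_{\ell''}$.
The coset branching functions are defined by
\[
\chi^{\ell'}_{\la'}\chi^{\ell''}_{\la''}
=\sum_{\la\in P_\ell^+}b^\la_{\la'\la''}(q)\,\chi_\la^\ell .
\]
Take $(c',\beta')\in\Tc^{\ell'}([\la'])$,
$(c'',\beta'')\in\Tc^{\ell''}([\la''])$ and partitions
$\eta^{(1)},\dots,\eta^{(n)}$. Concatenate the two paths to a continuous
path $p$ on $[0,\ell]$. Let $c$ be the infinite multiset consisting of
\begin{itemize}
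\item the strings of $c'$;
\item for all $a$ and all $i\ge1$, a string of color $a$, length $\ell'$
and corigging $d_a\eta_i^{(a)}$;
\item the strings of $c''$, lengthened by $\ell'$.
\end{itemize}
All strings keep their coriggings, and their riggings are computed from $p$.

\begin{theorem}\label{branch}
In every affine type and for all $\la,\la',\la''$ as above,
\[
b^\la_{\la'\la''}(q)=\sum q^{E(c',\beta')+E(c'',\beta'')+\sum_ad_a|\eta^{(a)}|}.
\]
The sum is over the data for which $p(\ell)=-\la^*$ and $c$ is
$\la^*$-bounded and semistable.
\end{theorem}

\section{Proofs of Theorems \ref{marked}, \ref{char} and \ref{branch}}
\label{sec proof}

We show that $\Theta_R^\ell$ is a combination of level $\ell$ characters,
and compute its coefficients in two ways. For marked $R$ and
$\zeta\in P^+$ put
\[
S_R=\sum_{b\in\Yc(R)}q^{-\cc(b)}e^{\wt b},\qquad
Z_\zeta(R)=\sum_{\substack{b\in\Yc(R)\\ b\ \zeta\text{-bounded}}}
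q^{-\cc(b)}\chi_{\zeta+\wt b}.
\]
In the second sum $\zeta+\wt b$ is dominant by concavity, so the sum is
finite. We have $Z_0(R)=\chi_R$. By \eqref{energy}, the powers of $q$ in
$Z_\zeta(R)$ are bounded below independently of $\zeta$.

Let $W_\zeta=Z_\zeta(\emptyset)$. Taking the coriggings as new riggings
shows that
\begin{equation}\label{W}
[W_\zeta:\la]=K_{\la R_\zeta}(q^{-1}).
\end{equation}
Since $W_\zeta=\chi_\zeta+O(q)$, the $W_\zeta$ form a topological basis of
$\Fc^{\Wb}$ over $\Q((q))$. Finally, for $R$ of level at most $\ell$, let
$G^\ell_R(\la,\zeta)=\sum q^{E(c,\beta)}$. This sum is over the
$(c,\beta)\in\Tc^\ell(R)$ with $\la+p(\ell)=\zeta$ and with $c$ semistable
and $\la$-bounded.

\subsection{Gluing}

Let $R$ and $R'$ be marked, with $R$ of level at most $\ell$. Fix a
strictly dominant $\xi\in M$. It has the form $\sum_a\xi_at_a\omega_a$ with
positive integers $\xi_a$. For large $N$ define $R_N$ by
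\[
\La_{R_N}(u)=\La_R(u)+N\min(u,\ell)\,\xi+\La_{R'}\bigl((u-\ell)_+\bigr),
\]
where $v_+=\max(v,0)$. Thus $R_N$ consists of $R$, the pairs
$(a,j+t_a\ell)$ for $(a,j)\in R'$, and many copies of each $(a,t_a\ell)$.
Give $R_N$ the marks of $R$ at the positions $k<\ell$, followed by the
marks of $R'$. Put
$\kappa_N=\frac12\int_0^\ell(|\dot\La_R+N\xi|^2-|\dot\La_R|^2)\,du$.

\begin{lemma}\label{glue}
Let $\la\in P_\ell^+$. As $N\to\infty$,
\begin{align}
q^{\kappa_N}S_{R_N}&\to\Theta_R^\ell\,S_{R'},\label{glueS}\\
q^{\kappa_N}\chi_\la\chi_{R_N}&\to
\sum_{\zeta\in P^+}G_R^\ell(\la,\zeta)\frac{Z_\zeta(R')}{\qq_\zeta}.
\label{glueZ}
\end{align}
\end{lemma}

\begin{proof}
Cut $b\in\Yc(R_N)$ into three parts, keeping all coriggings. Let $c$
consist of the strings shorter than $\ell$, let $b^=$ consist of those of
length $\ell$, and let $b'$ consist of the longer ones, shortened by
$\ell$. Put $\beta=\ga_{b^=}+\ga_{b'}-N\xi$. The path of $b$ is the path of
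$(c,\beta)$ followed by that of $b'$. So \eqref{energy} gives
\begin{equation}\label{cut}
\kappa_N-\cc(b)=E(c,\beta)+\sum_{s\in b^=}y_s-\cc(b').
\end{equation}
By Lemma~\ref{roots}(2), the conditions $(C_k)$ with $k<\ell$ involve only
$c$. The others involve only $b'$. Together they say that
$(c,\beta)\in\Tc^\ell(R)$ and $b'\in\Yc(R')$.

Below a fixed power of $q$, only a finite set of triples $(c,\beta,b')$ can
contribute, and this set does not depend on $N$. For each triple, the
number of strings of each color in $b^=$ is determined and tends to
infinity with $N$. The sum over their coriggings tends to $1/\qq_\infty$.
This proves \eqref{glueS}.

For \eqref{glueZ} use \eqref{LR}, and put $\zeta=\la+p(\ell)$. The
configuration $b$ is $\la$-bounded if and only if $c$ is $\la$-bounded,
$b'$ is $\zeta$-bounded, and $y_s\le(\ga_s|\zeta)$ on $b^=$. In that case
$b$ is semistable if and only if $c$ is, by Lemma~\ref{roots}(2). The sum
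over the coriggings of $b^=$ tends to $1/\qq_\zeta$ if $\zeta$ is dominant,
and is eventually empty otherwise.
\end{proof}

Let $f\mapsto f^*$ be the involution $e^\mu\mapsto e^{-\mu}$ of $\Fc$.

\begin{lemma}\label{large}
As $\ell\to\infty$, we have
$\Theta^\ell_\emptyset\to S_\emptyset S_\emptyset^*/\qq_\infty$. For fixed
$\la$ we have $G^\ell_\emptyset(\la,\zeta)\to[W_\zeta:\la]$, uniformly in
$\zeta$.
\end{lemma}

\begin{proof}
Let $(c,\beta)\in\Tc^\ell(\emptyset)$ have $E\le m$, where $\ell>2m$. The
derivative $\dot p$ takes values in $M$, so it is nonzero on a set of
measure at most $m$. Its coordinates in the basis $\ga_a$ are
nondecreasing. Hence $\dot p=0$ on $(m,\ell-m)$.

Let $b$ consist of the strings of $c$ of length at most $m$. Let $b'$
consist of the others, with $u$ replaced by $\ell-u$ and with the same
coriggings. Then $b,b'\in\Yc(\emptyset)$ and
\[
\beta=-\ga_{b'},\qquad E(c,\beta)=-\cc(b)-\cc(b'),\qquad
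p(\ell)=\wt b-\wt b' .
\]
Every pair with $-\cc(b)-\cc(b')\le m$ arises exactly once. This gives the
first limit.

If $c$ is semistable, then $b$ is empty by Remark~\ref{swap}. Conversely,
let $b$ be empty and $\ell\ge m+(\la|\theta)$. Then $\la$-boundedness of
$c$ implies its semistability, by Lemma~\ref{roots}(2). The riggings of $c$
exceed those of $b'$ by $(\ga_s|p(\ell))$. So $c$ is $\la$-bounded exactly
when $b'$ is $\zeta$-bounded, where $\zeta=\la+p(\ell)=\la-\wt b'$. This
gives the second limit.
\end{proof}

\subsection{Factorization}

Put $U=\sum_\zeta[W_\zeta:0]\,W_\zeta/\qq_\zeta=1+O(q)$.

\begin{prop}\label{factor}
For all $\la\in P^+$ and all marked $R$,
\begin{align}
\chi_\la U&=\sum_{\zeta\in P^+}[W_\zeta:\la]\frac{W_\zeta}{\qq_\zeta},
\label{cauchy}\\
S_R&=\chi_R\,S_\emptyset .\label{SR}
\end{align}
\end{prop}

\begin{proof}
Glue $\emptyset$ to $R$. The left side of \eqref{glueZ} is $\chi_\la$ times
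its value at $\la=0$, so the same is true of the right side. Letting
$\ell\to\infty$ and using Lemma~\ref{large}, we obtain
\begin{equation}\label{module}
\chi_\la\sum_\zeta[W_\zeta:0]\frac{Z_\zeta(R)}{\qq_\zeta}
=\sum_\zeta[W_\zeta:\la]\frac{Z_\zeta(R)}{\qq_\zeta}.
\end{equation}
For $R=\emptyset$ this is \eqref{cauchy}.

Let $\Psi$ be the continuous $\Q((q))$-linear endomorphism of $\Fc^{\Wb}$
with $\Psi(W_\zeta)=Z_\zeta(R)$. By \eqref{cauchy} and \eqref{module},
$\Psi(\chi_\la U)=\chi_\la\Psi(U)$. Hence $\Psi(fU)=f\Psi(U)$ for all
$f\in\Fc^{\Wb}$. Since $U$ is invertible, $\Psi$ is multiplication by
$\Psi(1)=\chi_R$. That is, $Z_\zeta(R)=\chi_RW_\zeta$.

Fix $\mu\in P$ and let all $\langle h_a,\zeta\rangle$ tend to infinity. By
definition $[Z_\zeta(R):\zeta+\mu]$ tends to the coefficient of $e^\mu$ in
$S_R$. Write $\chi_R=\sum_\nu c_\nu e^\nu$, a finite sum. For large $\zeta$
the Weyl character formula gives
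$[\chi_RW_\zeta:\zeta+\mu]=\sum_\nu c_\nu[W_\zeta:\zeta+\mu-\nu]$. This
tends to the coefficient of $e^\mu$ in $\chi_RS_\emptyset$.
\end{proof}

Take $R'=\emptyset$ in Lemma~\ref{glue}. By \eqref{glueS} and \eqref{SR},
$q^{\kappa_N}\chi_{R_N}\to\Theta^\ell_R$. So \eqref{glueZ} becomes
\begin{equation}\label{spinon}
\chi_\la\Theta^\ell_R=\sum_{\zeta\in P^+}G^\ell_R(\la,\zeta)
\frac{W_\zeta}{\qq_\zeta}\qquad(\la\in P_\ell^+).
\end{equation}

\begin{lemma}\label{U}
$U=\Pi$.
\end{lemma}

\begin{proof}
By \eqref{spinon} and Lemma~\ref{large},
$U=S_\emptyset S_\emptyset^*/\qq_\infty$. The part of $S_\emptyset$ that
comes from the single color $a$ is
\[
\sum_\nu\frac{q^{(2n(\nu)+|\nu|)|\ga_a|^2/2t_a}\,e^{-|\nu|\ga_a/t_a}}{b_\nu(q_a)} .
\]
Here $\nu$ runs over partitions, $n(\nu)=\sum_i(i-1)\nu_i$ and
$b_\nu(t)=\prod_i(t;t)_{m_i(\nu)}$. The principal specializations of the
Hall--Littlewood identities in \cite[III.4, Ex.~1 and III.5, Ex.~1]{Mac} are
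\[
\sum_\nu\frac{t^{2n(\nu)}z^{|\nu|}}{b_\nu(t)}=\frac1{(z;t)_\infty},\qquad
\sum_\nu\frac{t^{n(\nu)}z^{|\nu|}}{b_\nu(t)}
=\frac1{(z;t)_\infty(tz^2;t^2)_\infty}.
\]
They show that this part equals \eqref{Pia}.

Let $C$ be the cone spanned by the $\alpha_a$. The series $\log(U/\Pi)$ is
$\Wb$-invariant and its weights lie in $C\cup-C$. By the above, none of
these weights is a multiple of a simple root. Suppose the series is
nonzero. Choose a weight $\mu\in C$ of it with least height, and $a$ with
$\langle h_a,\mu\rangle>0$. Then $s_a\mu$ still has a positive coordinate,
so it lies in $C$. It has smaller height, a contradiction.
\end{proof}

With Lemma~\ref{U}, identity \eqref{cauchy} is the character form of BGG
reciprocity for current algebras; compare \cite{CI}.

\subsection{The fermionic side}

For $\la\in P_\ell^+$ let $X_{\la R}=\sum_{b\in\RC^\ell(\la;R)}q^{-\cc(b)}$.

\begin{prop}\label{X}
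$X_{\la R}=G_R^\ell(\la^*,0)$ and
$\Theta^\ell_R=\sum_{\la\in P^+_\ell}X_{\la R}\,\chi^\ell_\la$.
\end{prop}

\begin{proof}
Let $(c,\beta)$ contribute to $G^\ell_R(\la^*,0)$. By concavity,
$(\ga_a|\la^*+p(u))$ is nonnegative on $[0,\ell]$, and it vanishes at
$\ell$. So $\beta-\dot\La_R(\ell^-)$ is dominant. Hence $\beta$ is
dominant, and is a nonnegative integer combination of the $\ga_a$. Adjoin
to $c$ the corresponding numbers of strings of length $\ell$ and corigging
zero. By Lemma~\ref{roots}(2), this is a bijection onto the $\la^*$-bounded
elements of $\Bc(R)$ of weight $-\la^*$ with lengths at most $\ell$. It
takes $E$ to $-\cc$. An element of weight $-\la^*$ is $\la^*$-bounded
exactly when it is a lowest weight vector. So Proposition~\ref{lowest}
gives the first claim.

Changing $\beta$ while keeping the coriggings shows that
\begin{equation}\label{theta}
\Theta^\ell_R=\frac1{\qq_\infty}\sum_{\beta\in M}T_{-\beta}(S_R^<),\qquad
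S_R^<=\sum_{(c,0)\in\Tc^\ell(R)}q^{E(c,0)}e^{p(\ell)} .
\end{equation}
Thus $\Theta_R^\ell$ is invariant under translations. It is
$\Wb$-invariant by \eqref{spinon}. For any element of $\Fc$ with both
invariances, the weights $\mu$ of the lowest power of $q$ satisfy
$(\mu|\theta)\le\ell$, since otherwise $T_{-\theta}$ would lower that
power. Subtracting characters one power at a time, we obtain
$\Theta^\ell_R=\sum_{\la\in P_\ell^+}c_\la\chi_\la^\ell$ with
$c_\la\in\Q((q))$.

By \eqref{WK}, $[\chi_\mu^\ell/\Pi:\la]$ is $1$ for $\mu=\la$ and $0$ for
the other $\mu\in P_\ell^+$. Therefore
\[
c_\la=[\Theta_R^\ell/\Pi:\la]=[\chi_{\la^*}\Theta^\ell_R/\Pi:0].
\]
By \eqref{cauchy} and Lemma~\ref{U}, $[f/\Pi:0]$ is the coefficient of
$W_0$ in $f$, for every $f\in\Fc^{\Wb}$. Now \eqref{spinon} gives
$c_\la=G_R^\ell(\la^*,0)$.
\end{proof}

\subsection{The alternating side}

It remains to prove $X_{\la R}=K^\ell_{\la R}$. We first treat $R=R_\mu$. A
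bar denotes the substitution $q\mapsto q^{-1}$.

\begin{lemma}\label{herm}
For $\mu,\zeta\in P^+$, the sums $G^\ell_{R_\mu}(0,\zeta)$ are Laurent
polynomials, and
$\overline{G^\ell_{R_\mu}(0,\zeta)}=G^\ell_{R_\zeta}(0,\mu)$.
\end{lemma}

\begin{proof}
The sum $G^\ell_{R_\mu}(0,\zeta)$ runs over the pairs with $x_s,y_s\ge0$
and $p(\ell)=\zeta$. The path $\pi=p-\La_{R_\mu}+\mu$ goes from $\mu$ to
$\zeta$. Its derivative jumps by $\ga_s$ at $u_s$, and
$(\ga_s|\pi(u_s))=x_s+y_s$. Moreover
\[
E=\frac12\int_0^\ell|\dot\pi|^2du+(\mu|\dot\pi(0))+\sum_sy_s .
\]
Replace $\pi(u)$ by $\pi(\ell-u)$ and $u_s$ by $\ell-u_s$, and exchange
$x_s$ with $y_s$. This is a bijection onto the pairs counted by
$G^\ell_{R_\zeta}(0,\mu)$. The new exponent is
\[
E'=\frac12\int_0^\ell|\dot\pi|^2du-(\zeta|\dot\pi(\ell))+\sum_sx_s .
\]
Integration by parts gives $E+E'=0$. In particular $E$ is bounded above, so
the sums are finite.
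\end{proof}

\begin{lemma}\label{columns}
$X_{\la R_\mu}=K^\ell_{\la R_\mu}$ for all $\mu\in P^+$ and
$\la\in P_\ell^+$.
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be the matrices with entries $X_{\la R_\mu}$ and
$K^\ell_{\la R_\mu}$, with rows $\mu\in P^+$ and columns $\la\in P_\ell^+$.
By \eqref{WK}, \eqref{cauchy}, \eqref{W} and Lemma~\ref{U},
\[
\chi^\ell_\la=\sum_\zeta\overline{K^\ell_{\la R_\zeta}}\,
\frac{W_\zeta}{\qq_\zeta}.
\]
Proposition~\ref{X} and \eqref{spinon} then show that $X\overline Y^t$ has
entries $G^\ell_{R_\mu}(0,\zeta)$. By Lemma~\ref{herm},
\begin{equation}\label{XY}
X\overline Y^t=Y\overline X^t .
\end{equation}

Let $X_0,Y_0$ be the square submatrices with rows in $P_\ell^+$. If
$K_{\nu R_\mu}\neq0$ with $\nu$ dominant, then $\mu-\nu$ lies in the cone
$C$, so $(\nu|\theta)\le(\mu|\theta)$. Hence for $\mu\in P_\ell^+$ only
$\beta=0$ contributes to \eqref{Kl}. It follows that $X_0$ and $Y_0$ are
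both unitriangular for the order defined by $C$.

By \eqref{XY}, the unitriangular matrix $Y_0^{-1}X_0$ equals its barred
transpose. So it is the identity, and $X_0=Y_0$. Restricting only the
columns of \eqref{XY} to $P_\ell^+$ now gives
$X\overline Y_0^t=Y\overline Y_0^t$. Hence $X=Y$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{marked} and \ref{char}]
By unitriangularity there is a finite expansion
$\chi_R=\sum_\mu c_\mu\chi_{R_\mu}$ with $c_\mu\in\Z[q,q^{-1}]$. By
\eqref{SR}, $S_R=\sum_\mu c_\mu S_{R_\mu}$.

Separate the strings of length at least $\ell$ in $b\in\Yc(R)$, and let
$\beta$ be the sum of their vectors $\ga_s$. These strings do not enter the
conditions $(C_k)$, and $\La_R$ is constant on $[\ell,\infty)$. So
\eqref{energy} gives
\[
S_R=\sum_{\beta\in M\cap C}J_\beta\,T_{-\beta}(S_R^<).
\]
Here $J_\beta$ is the sum of
$q^{\frac12\int_\ell^\infty|\dot p|^2+\sum y_s}e^{p(\infty)-p(\ell)}$ over
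the choices of the long strings and their coriggings. It does not depend on
$R$, its weights lie in $-C$, and $J_0=1$. The same formula holds for each
$R_\mu$.

Hence $f=S_R^<-\sum_\mu c_\mu S^<_{R_\mu}$ satisfies
$\sum_\beta J_\beta T_{-\beta}(f)=0$. If $f$ were nonzero, a weight of $f$
of greatest height would survive in this sum. So $f=0$, and \eqref{theta}
gives $\Theta_R^\ell=\sum_\mu c_\mu\Theta^\ell_{R_\mu}$. By
Proposition~\ref{X}, Lemma~\ref{columns} and the linearity of \eqref{Kl},
\[
X_{\la R}=\sum_\mu c_\mu X_{\la R_\mu}
=\sum_\mu c_\mu K^\ell_{\la R_\mu}=K^\ell_{\la R}.
\]
This is Theorem~\ref{marked}, which contains Theorem~\ref{main}.
Theorem~\ref{char} follows from Proposition~\ref{X} and
$\chi_{[\rho]}=\chi_\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{branch}}

Glue $[\la']$ to $[\la'']$ at $\ell'$. The resulting $R_N$ has level at
most $\ell$. Cut an element of $\Tc^\ell(R_N)$ at $\ell'$, as in the proof
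of Lemma~\ref{glue}. The pieces are a pair
$(c',\beta')\in\Tc^{\ell'}([\la'])$, the strings of length $\ell'$, and a
pair $(c'',\beta'')\in\Tc^{\ell''}([\la''])$. Write the coriggings of the
middle piece as $d_a\eta^{(a)}_i$. As in \eqref{cut},
\[
\kappa_N+E=E(c',\beta')+E(c'',\beta'')+\sum_ad_a|\eta^{(a)}|.
\]
For fixed outer pieces, the number of strings of each color in the middle
piece tends to infinity. Hence
\[
q^{\kappa_N}\Theta^\ell_{R_N}\to
\Theta^{\ell'}_{[\la']}\Theta^{\ell''}_{[\la'']}
=\chi^{\ell'}_{\la'}\chi^{\ell''}_{\la''}.
\]
Apply the continuous functional $f\mapsto[f/\Pi:\la]$. By
Proposition~\ref{X},
$b^\la_{\la'\la''}=\lim_Nq^{\kappa_N}G^\ell_{R_N}(\la^*,0)$. By
Lemma~\ref{roots}(1), semistability is tested on submultisets of bounded
size. So for fixed data and large $N$, the conditions defining
$G^\ell_{R_N}(\la^*,0)$ are those in the theorem. \qed

\section{Skew shapes in type $A$}\label{sec skew}

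Now let $\gh$ be of type $A_{n-1}^{(1)}$, and identify partitions having at
most $n$ parts with weights. We use the bijection $\overline\psi$ from
Littlewood--Richardson tableaux to rigged configurations of
\cite[Section 8]{SS}. The quantum numbers of \cite{SS} are identified with
our coriggings, so a singular string is one with $x_s=0$.

The multiset $R_\rho$ is the list of columns of $\rho$. Let
$\mathrm{CST}(\rho')$ be the set of column-strict tableaux $t$ with column
lengths $\rho_k-\rho_n$ and entries at most $w=\rho_1-\rho_n$. Put
\[
M_i^{(k)}(t)=\#\{j\mid t_{j,k}\le w-i\}-\#\{j\mid t_{j,k+1}\le w-i\}.
\]

\begin{theorem}\label{skew}
Let $T$ be a Littlewood--Richardson tableau for the sequence
$R_\rho\cup R$, and let $b=\overline\psi(T)$. The following are equivalent.
\begin{enumerate}
\item The letters of $T$ that belong to $R_\rho$ occupy the shape $\rho$.
\item $b$ satisfies $(C_0)$ with the mark $\rho$.
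\item There is $t\in\mathrm{CST}(\rho')$ such that $M_i^{(k)}(t)\le p_k(i)$
for all $i,k\ge1$, and $M_{u_s}^{(a_s)}(t)\le y_s$ for all $s\in b$.
\end{enumerate}
\end{theorem}

By \cite[Theorem 8.2]{SS}, $\overline\psi$ matches the level-restricted
tableaux with the level-restricted rigged configurations. Conjecture 8.3 of
\cite{SS} asserts that it matches the subsets of these defined by (1) and
(3). It therefore follows from Theorem~\ref{skew}. Related bounds for
unrestricted rigged configurations appear in \cite{DS,Sch}. The proof needs
one lemma.

\begin{lemma}\label{virtual}
An element $b\in\Bc(R)$ with path $p$ remains semistable when any strings
of the form $(a,u,p_a(u))$ are adjoined.
\end{lemma}

\begin{proof}
Allow the new strings to have real lengths. Suppose that $\cc(S\cup V)<0$,
where $S\subset b$ and $V$ consists of new strings. Choose $|V|$ minimal,
and then the number of distinct lengths in $V$ minimal. Then $V$ is
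nonempty and its lengths are positive. No string of $V$ has the color and
length of a string of $b\setminus S$, since replacing it by that string
would not increase the cocharge.

Let $V_0$ consist of all strings of $V$ of one length $u$, put
$\beta=\ga_{V_0}$, and vary $u$. Up to a constant the cocharge is
\[
\tfrac12|\beta|^2u+(\beta|\La_R(u))
-\sum_{s\in b\setminus S}(\beta|\ga_s)\min(u,u_s)
+\sum_{s\in V\setminus V_0}(\beta|\ga_s)\min(u,u_s).
\]
This tends to infinity with $u$. It is concave until $u$ meets $0$, a
length in $V\setminus V_0$, or the length of a string of $b\setminus S$
whose color occurs in $V_0$. So the cocharge is negative at one of these
points, contrary to minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{skew}]
(1)$\Leftrightarrow$(2). By \cite[Section 4]{KSS} and
\cite[Section 8.3]{SS}, $\overline\psi$ is determined by two reductions of
the last rectangle. As long as $R$ is nonempty, neither affects the letters
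of $R_\rho$. We show that neither affects the truth of (2).

In the first reduction, a last rectangle $(a,j)$ with $a>1$ is replaced by
$(a-1,j),(1,j)$, and the strings $(k,j,0)$ with $k<a$ are adjoined to $b$.
The path does not change. Lemma~\ref{virtual}, applied to the configuration
$\tilde b$ of Remark~\ref{swap}, shows that (2) is preserved. The converse
is immediate.

In the second, a last rectangle $(1,j)$ is replaced by $(1,j-1)$, and the
map $\overline\delta$ is applied. Starting from $i_0=j$, this map selects
for $k=1,2,\dots$ a shortest singular string of color $k$ and length
$i_k\ge i_{k-1}$. It stops at the first color $r$ for which there is none.
The selected strings are shortened by one and stay singular, and the other
strings keep their coriggings.

Regard $b$, with its coriggings kept, as a configuration $b_1$ for the
shortened sequence. This lowers by one the riggings of color $1$ and length
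at least $j$. So $b_1$ is $\omega_1$-bounded, and it is semistable by
Lemma~\ref{roots}(2). If $r>1$, the operator $e_1$ shortens the selected
string of color $1$ and gives it rigging zero. It makes the other riggings
of color $1$ and length at least $i_1$ positive. It lowers by one the
riggings of color $2$ and length at least $i_1$. Continuing in this way
gives $\overline\delta b=e_{r-1}\cdots e_1b_1$. By Proposition~\ref{B},
condition (2) holds for $b$ if and only if it holds for
$\overline\delta b$.

We may thus assume $R=\emptyset$. By Remark~\ref{swap}, (2) then says that
$b$ is empty. This means that $T$ has shape $\rho$.

(2)$\Leftrightarrow$(3). We may assume $\rho_n=0$. For $i\ge1$, let
$z_k(i)+\rho_k-\rho_{k+1}$ be the least corigging of color $k$ and length
$i$, or $p_k(i)$ if there is no such string. Put $z_k(0)=0$. Note that
$z_k(i)\ge\rho_{k+1}-\rho_k$. A positive root of type $A$ contains each
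simple root at most once. So Lemmas~\ref{roots}(1) and~\ref{virtual} show
that (2) is equivalent to
\begin{equation}\label{chain}
\sum_{k=1}^{n-1}\bigl(z_k(i_k)+(i_k-i_{k-1})_+\bigr)\ge0
\quad\text{for all integers $i_1,\dots,i_{n-1}\ge0$,}
\end{equation}
where now $i_0=0$.

Encode $t$ by the functions $c_k(i)=\#\{j\mid t_{j,k}>w-i\}$ for
$1\le k\le n$. Such functions come from a tableau if and only if
\begin{gather*}
c_k(0)=0,\qquad c_k(i+1)-c_k(i)\in\{0,1\},\qquad
c_k(i)=\rho_k\quad(i\ge w),\\
\rho_k-c_k(i)\ge\rho_{k+1}-c_{k+1}(i).
\end{gather*}
The inequalities in (3) say that $z_k(i)\ge c_{k+1}(i)-c_k(i)$. If they
hold, then
\[
\sum_kz_k(i_k)\ge\sum_k\bigl(c_k(i_{k-1})-c_k(i_k)\bigr)
\ge-\sum_k(i_k-i_{k-1})_+,
\]
which is \eqref{chain}.

Conversely, assume \eqref{chain}. Define $c_1(i)=\min(i,w)$ and
\[
c_{k+1}(i)=\min\Bigl\{\rho_{k+1},\
\min_{j\ge0}\bigl(c_k(j)+z_k(j)+(i-j)_+\bigr)\Bigr\}.
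\]
The increments lie in $\{0,1\}$, and $j=i$ gives
$c_{k+1}(i)-c_k(i)\le z_k(i)$. Since $c_k(j)+(i-j)_+\ge c_k(i)$, we have
$\rho_k-c_k(i)\ge\rho_{k+1}-c_{k+1}(i)\ge0$. In particular $c_k(i)=\rho_k$
for $i\ge w$.

It remains to check $c_{k+1}(0)=0$. Taking $j=0$ gives $c_{k+1}(0)\le0$ by
induction. For the reverse inequality, unwind the recursion. If it stops at
some $\rho_h$, the value is at least
$\rho_h+\sum_{m=h}^k(\rho_{m+1}-\rho_m)\ge0$. Otherwise the value is a left
side of \eqref{chain} with $i_{k+1}=\dots=i_{n-1}=0$, and again it is
nonnegative. This proves (3).
\end{proof}

\begin{rem}\label{compare}
Take $\rho=\la$. In our notation, \cite[Definition 5.5]{SS} imposes
$u_s\le\ell$ and $x_s\ge M^{(a_s)}_{\ell-u_s}(t)$ for some $t$. Apply the
proof of (3)$\Rightarrow$(2) to the lengths $\ell-u_s$ and the labels
$x_s$. It shows that these bounds imply \eqref{ineq}. By
\cite[Theorem 5.7]{SS}, Theorem~\ref{main} and Proposition~\ref{paths}, the
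two sets of level-restricted rigged configurations have the same size.
Hence they coincide, and Theorem~\ref{main} specializes in type $A$ to
\cite[Theorem 5.7]{SS}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AK} E.~Ardonne and R.~Kedem, \emph{Fusion products of
Kirillov--Reshetikhin modules and fermionic multiplicity formulas},
J. Algebra 308 (2007).

\bibitem{BKP} M.~Butorac, S.~Ko\v{z}i\'c and M.~Primc, \emph{Parafermionic
bases of standard modules for affine Lie algebras}, Math. Z. 298 (2021).

\bibitem{CI} V.~Chari and B.~Ion, \emph{BGG reciprocity for current
algebras}, Compos. Math. 151 (2015).

\bibitem{DS} L.~Deka and A.~Schilling, \emph{New fermionic formula for
unrestricted Kostka polynomials}, J. Combin. Theory Ser. A 113 (2006).

\bibitem{DK} P.~Di Francesco and R.~Kedem, \emph{Proof of the combinatorial
Kirillov--Reshetikhin conjecture}, Int. Math. Res. Not. (2008).

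\bibitem{Ge} G.~Georgiev, \emph{Combinatorial constructions of modules for
infinite-dimensional Lie algebras, II. Parafermionic space}, q-alg/9504024.

\bibitem{HKOTT} G.~Hatayama, A.~Kuniba, M.~Okado, T.~Takagi and Z.~Tsuboi,
\emph{Paths, crystals and fermionic formulae}, MathPhys Odyssey 2001,
Birkh\"auser, 2002.

\bibitem{HKOTY} G.~Hatayama, A.~Kuniba, M.~Okado, T.~Takagi and Y.~Yamada,
\emph{Remarks on fermionic formula}, Contemp. Math. 248 (1999).

\bibitem{Kac} V.~G.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem{Kas} M.~Kashiwara, \emph{Similarity of crystal bases}, Contemp.
Math. 194 (1996).

\bibitem{KSS} A.~N.~Kirillov, A.~Schilling and M.~Shimozono, \emph{A
bijection between Littlewood--Richardson tableaux and rigged
configurations}, Selecta Math. 8 (2002).

\bibitem{KNS} A.~Kuniba, T.~Nakanishi and J.~Suzuki, \emph{Characters in
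conformal field theories from thermodynamic Bethe ansatz}, Modern Phys.
Lett. A 8 (1993).

\bibitem{KSY} A.~Kuniba, R.~Sakamoto and Y.~Yamada, \emph{Tau functions in
combinatorial Bethe ansatz}, Nuclear Phys. B 786 (2007).

\bibitem{LS} C.~Lenart and T.~Scrimshaw, \emph{On higher level
Kirillov--Reshetikhin crystals, Demazure crystals, and related uniform
models}, J. Algebra 539 (2019); arXiv:1809.02908.

\bibitem{Mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall
polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{OSSc} M.~Okado, A.~Schilling and T.~Scrimshaw, \emph{Rigged
configuration bijection and proof of the $X=M$ conjecture for
nonexceptional affine types}, J. Algebra 516 (2018).

\bibitem{OSSh} M.~Okado, A.~Schilling and M.~Shimozono, \emph{Crystal bases
and $q$-identities}, Contemp. Math. 291 (2001).

\bibitem{OT} M.~Okado and R.~Takenaka, \emph{Parafermionic bases of
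standard modules for twisted affine Lie algebras of type $A_{2l-1}^{(2)}$,
$D_{l+1}^{(2)}$, $E_6^{(2)}$ and $D_4^{(3)}$}, Algebr. Represent. Theory 26
(2023).

\bibitem{Sch} A.~Schilling, \emph{Crystal structure on rigged
configurations}, Int. Math. Res. Not. (2006); math/0508107.

\bibitem{SScr} A.~Schilling and T.~Scrimshaw, \emph{Crystal structure on
rigged configurations and the filling map}, Electron. J. Combin. 22 (2015).

\bibitem{SS} A.~Schilling and M.~Shimozono, \emph{Fermionic formulas for
level-restricted generalized Kostka polynomials and coset branching
functions}, Comm. Math. Phys. 220 (2001); math/0001114.

\bibitem{ST} A.~Schilling and P.~Tingley, \emph{Demazure crystals,
Kirillov--Reshetikhin crystals, and the energy function}, Electron. J.
Combin. 19 (2012).

\end{thebibliography}

\end{document}
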